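# Cold-start sampling of convex bodies with thermal billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known algorithm for sampling a near-isotropic convex body or log-concave density in $\mathbb R^n$ without a warm start uses $\tilde O(n^{5/2})$ membership queries. It has been suggested that this may be optimal. We show that it is not: $\tilde O(n^{13/6})$ queries suffice. For symmetric near-isotropic targets, and for a standard Gaussian restricted to any convex set containing the unit ball, $\tilde O(n^2)$ queries suffice. This matches the best bound known from a warm start. With a separation oracle, the complexity of these last two problems is $\tilde\Theta(n)$.

## 1. Introduction

Let $\pi\propto e^{-U}$, where $U:\mathbb R^n\to\mathbb R\cup\{\infty\}$ is closed and convex and $n\ge2$. Let $B$ denote the Euclidean unit ball. As in [KV26], we normalize so that
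$$B\subset\{U\le \inf U+10n\}.\tag{1}$$
A *membership query* asks whether a point lies in the epigraph of $U$; one evaluation of $U$ answers it. A *separation query* also returns a separating hyperplane when the answer is no. For the uniform measure on a convex body $K$, these are the usual oracles, and (1) says $B\subset K$.

To *sample* means to output a point whose law is within $\varepsilon\le1/2$ of the target in total variation (TV). No initial sample is supplied. We use real arithmetic and count expected queries. The notation $\tilde O$ hides powers of logarithms of the parameters, including $1/\varepsilon$.

### Previous results

From a warm start, near-isotropic bodies can be sampled with $\tilde O(n^2)$ membership queries [KLS97, K23]. Liu, Peng, Stepin and Tang [LPST26] recently obtained $\tilde O(n^2\sqrt\kappa)$ from a warm start when $\operatorname{Cov}\pi\preceq\kappa I$. They simulate reflected kinetic dynamics, using the relaxation bound of Eberle and Lörler [EL26].

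From a cold start, the bound for near-isotropic bodies was $\tilde O(n^3)$, due to Cousins and Vempala [CV18]. Kook and Vempala improved it to $\tilde O(n^{2.75})$ [KV25] and then to $\tilde O(n^{2.5})$ [KV26], also for log-concave densities. For a restricted standard Gaussian the best bound is also $\tilde O(n^{2.5})$ [KV25]. I know of no better cold-start bounds with a separation oracle.

Kook and Vempala ask for the best possible cold-start complexity. They write that it is "conceivable that $n^{2.5}$ is the best possible", because the idealized speedy walk needs that many steps [KV26].

### New results

**Theorem 1.** Assume (1). Let $h\ge1$, $y\in\mathbb R^n$ and $m=n+|y|^2/h$. The density proportional to $e^{-U(x)-|x-y|^2/2h}$ can be sampled with $\tilde O(m^2\sqrt h)$ membership queries, or with $\tilde O(m\sqrt h)$ separation queries.

**Theorem 2.** Assume (1), and that $\mathbb E_\pi XX^\top\preceq\kappa I$ for a given $\kappa\ge1$.

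- **(a)** If $\pi$ is symmetric about the origin, it can be sampled with $\tilde O(n^2\sqrt\kappa)$ membership queries, or with $\tilde O(n\sqrt\kappa)$ separation queries.
- **(b)** In general, $\tilde O(n^{13/6}\sqrt\kappa)$ membership queries suffice, as do $\tilde O(n^{7/6}\sqrt\kappa)$ separation queries.

**Theorem 3.** Sampling the uniform measure, or the restricted standard Gaussian, on an unknown rotation of $[-\sqrt3,\sqrt3]^n$ with $\varepsilon=1/10$ requires $\Omega(n/\log n)$ separation queries.

Up to logarithms, the cold-start bounds are as follows.

| Target | Previous | Membership | Separation |
|---|---|---|---|
| Restricted standard Gaussian | $n^{5/2}$ | $n^2$ | $n$ (optimal) |
| Symmetric near-isotropic | $n^{5/2}$ | $n^2$ | $n$ (optimal) |
| General near-isotropic | $n^{5/2}$ | $n^{13/6}$ | $n^{7/6}$ |

I do not know whether the extra factor $n^{1/6}$ in the last row is necessary. Optimality is claimed only for separation queries, since the nearly quadratic membership lower bound of [V26] uses bodies that are not near-isotropic. Our guarantees are in TV, whereas [KV26] also controls Rényi divergences.

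### Method and credit

The starting point is the work of Du, Feng and Zhu [DFZ26]. They show that a convex wall costs nothing in a hypocoercivity estimate. Their corrector satisfies a Neumann condition, so it does not see the normal velocity at the wall. Convexity then gives the remaining boundary term a favorable sign.

We use this idea in two ways.

1. Since the corrector does not see the normal velocity, we may *resample* that velocity at each collision. Every collision then transfers momentum of order one, which bounds the number of collisions far from equilibrium.
2. The favorable sign persists for the nonlinear corrector built from the Brenier map, whose boundary condition linearizes to the Neumann condition. This gives decay of entropy, which a cold start requires.

For smooth potentials, the Brenier corrector is due to Lu [L26]; see [MW26, MSWW26] for Hamiltonian Monte Carlo with random integration times. Our collision rule is a Cercignani–Lampis kernel [CL71], run as a forward event chain [MDS20]. Normals are computed as in [LSV18].

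Theorem 2 combines Theorem 1 with a new cold-start analysis of the proximal sampler [LST21].

### Tools

Write $\gamma$ for the standard Gaussian measure, $G$ for an independent sample from it, and $\mathsf S$ for differential entropy. The letters $c,C$ denote positive absolute constants. A measure $\nu$ satisfies $T_2(h)$ if $W_2^2(\rho,\nu)\le2h\,\mathrm{KL}(\rho\|\nu)$ for all $\rho$. This property tensorizes, and an $L$-Lipschitz map multiplies $h$ by at most $L^2$.

- **(F1)** A $1/h$-strongly log-concave measure satisfies $T_2(h)$, $\operatorname{Var}f\le h\,\mathbb E|\nabla f|^2$, and $\log\mathbb Ee^{f}\le\mathbb Ef+h\|f\|_{\rm Lip}^2/2$. A round sphere with Ricci curvature $1/h$ also satisfies $T_2(h)$ [BGL14].
- **(F2)** If $X$ is isotropic and log-concave, and $t\le c/\log^2n$, then $\|\operatorname{Cov}(X\mid X+t^{-1/2}G)\|\le2$ except with probability $e^{-c/t}$ [KL24, Theorem 61].
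- **(F3)** A log-concave measure with covariance $\Sigma$ has Poincaré constant at most $C\|\Sigma\|\log n$ [K23]. It also satisfies $\mathbb E|f-\mathbb Ef|\le C\sqrt{\operatorname{tr}\Sigma}\,\mathbb E|\nabla f|$ [KLS95].
- **(F4)** For a density proportional to $e^{-H}$ on $\mathbb R^d$ with $H$ convex, $\mathbb EH\le\inf H+d$ and $\operatorname{Var}H\le d$ [FMW16].

We also use Brenier's theorem, stability of Brenier potentials, and McCann's almost-everywhere Monge–Ampère equation [Vi03].

## 2. Thermal billiards

**Proposition 4.** Let $B\subset\Omega\subset RB$ be a convex body in $\mathbb R^d$. Suppose its uniform measure $\pi_\Omega$ satisfies $T_2(\tau^2)$, where $\tau\ge1$. Then $\pi_\Omega$ can be sampled with $\tilde O(d\tau+R\sqrt d)$ separation queries, or with $d$ times as many membership queries.

Put $\Lambda=(2dR\tau/\varepsilon)^{C_0}$, with $C_0$ a large constant, and set
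$$\theta=\Lambda^{-3/4},\qquad T=4\tau.$$
In this section, "poly" means at most $(2dR\tau/\varepsilon)^C$ with $C$ independent of $C_0$. A quantity is *negligible* if it is at most $\mathrm{poly}\cdot\Lambda^{-c}$.

### 2.1 The process

Let $g$ be the gauge of $\Omega$. Choose a Borel subgradient $p(x)\in\partial g(x)$ and put $u=p/|p|$. For $x\notin\Omega$ we have $1/R\le|p|\le1$ and $p\cdot x=g(x)>1$, while $p\cdot y\le1$ for $y\in\Omega$. Hence
$$x\cdot u(x)\ge1,\qquad (x-y)\cdot u(x)\ge0\qquad(x\notin\Omega,\ y\in\Omega).\tag{2}$$

We use the steep wall $W=\Lambda(g-1)_+$. The particle moves by $\dot X=V$. Its velocity is constant between jumps, which occur at rate
$$\lambda(x,v)=\Lambda\,\mathbf 1_{x\notin\Omega}\,(p(x)\cdot v)_+ .$$
At a jump, $v$ is replaced by
$$v'=-\xi u+P_{u^\perp}\big(\sqrt{1-\theta^2}\,v+\theta G\big),\tag{3}$$
where $\xi$ is independent with density $se^{-s^2/2}$ on $s>0$.

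Call each straight segment a *flight*. Given the past, the velocity of a new flight has a density $q$ satisfying
$$\|\nabla q\|_1\le C\sqrt d/\theta.\tag{4}$$

A *round* starts from a point $X_0\in\Omega$ with an independent $V_0\sim\gamma$. It returns $\bar X=X_{\bar t}$, where $\bar t$ is independent with density $2(T-t)/T^2$ on $[0,T]$. In analyzing a round we assume only that $X_0$ has a density $\rho\le2/|B|$.

The process does not explode. Indeed, $|v'|^2\le|v|^2+\xi^2+|G|^2$. So the quantity $Q_t=1+|V_0|^2+\sum_{\text{jumps}}(1+\xi^2+|G|^2)$ jumps at rate at most $\Lambda\sqrt{Q_t}$. By Grönwall's inequality, all its moments are finite.

**Lemma 5.** The measure $f_*=e^{-W(x)}\gamma(v)$ is invariant. For every $t$, the density of $(X_t,V_t)$ is at most $\|\rho\|_\infty f_*$. Moreover,
$$\mathbb Ee^{W(X_t)/2}\le4R^d,\qquad(\mathbb E|V_t|^j)^{1/j}\le C_j\sqrt{d\log 2R}\quad(j\ge1).\tag{5}$$

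*Proof.* At fixed $x$, rule (3) sends the measure $\lambda(x,v)\gamma(dv)$ to $\lambda(x,-v)\gamma(dv)$. Along any line, for almost every $s$,
$$\tfrac{d}{ds}W(x+sv)=\lambda(x+sv,v)-\lambda(x+sv,-v).$$
Thus $f_*$ solves the integral form of the forward equation. The law of the process started from $f_*$ is the minimal nonnegative solution, so it is at most $f_*$. By non-explosion the two have equal mass, so they coincide.

The density bound holds at time zero and is therefore preserved. Finally,
$$\int e^{-W/2}=|\Omega|\int_0^\infty(1+2s/\Lambda)^de^{-s}\,ds\le2|\Omega|.$$
This gives the first bound in (5). It also gives $\mathbb Ee^{|V_t|^2/4}\le4R^d2^{d/2}$, which implies the second. ∎

### 2.2 Counting collisions

**Lemma 6.** The number $N$ of jumps in $[0,T]$ satisfies $\mathbb EN=\tilde O(d\tau+R\sqrt d)$. Also, $\mathbb P(\bar X\notin\Omega)$ is negligible.

*Proof.* The mean velocity change at a jump is $-(u\cdot v+\mathbb E\xi)u$, up to a vector of norm at most $\theta^2|v|$. Here $u\cdot v\ge0$ and $\mathbb E\xi\ge1$. By (2) and Dynkin's formula,
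$$\mathbb E[X_T\cdot V_T]\le\int_0^T\mathbb E|V_t|^2dt-\mathbb EN+\theta^2\Lambda\int_0^T\mathbb E|X_t||V_t|^2dt .$$
Use (5) and $|X_t|\le R+\int_0^t|V_s|\,ds$. The last term is negligible, and the bound on $\mathbb EN$ follows.

Next put $\beta=\Lambda^{-7/8}$. By (5), $\mathbb P(g(X_t)>1+\beta)$ is negligible. All other exterior points lie in the shell
$$\mathcal S=\{0<\operatorname{dist}(\cdot,\Omega)\le R\beta\}.$$
Let $\chi'(s)=\min(s/(R\beta),1)$ for $s\ge0$. The function $\chi(\operatorname{dist}(\cdot,\Omega))$ is convex and 1-Lipschitz, and its Laplacian is at least $\mathbf 1_{\mathcal S}/(R\beta)$. Integration by parts gives $\int_{\mathcal S}f\le R\beta\|\nabla f\|_1$ for every density $f$.

Apply this to the density of $x+sv$ with $v\sim q$. By (4), each flight spends conditional expected time at most
$$\int_0^T\min\Big(1,\frac{CR\beta\sqrt d}{\theta s}\Big)ds\le\mathrm{poly}\cdot\Lambda^{-1/16}$$
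in $\mathcal S$. The expected number of flights is poly, and $\bar t$ has density at most $2/T$. ∎

### 2.3 Entropy contraction

**Lemma 7.** Let $\rho'$ be the law of $\bar X$ conditioned on $\bar X\in\Omega$. Then
$$\mathrm{KL}(\rho'\|\pi_\Omega)\le\tfrac34\mathrm{KL}(\rho\|\pi_\Omega)+\text{negligible}.$$

*Proof.* Fix $\eta>0$ and put $Z_t=X_t+\eta G$, using the same $G$ for all $t$. Define
$$k_0=\mathrm{KL}(\rho\|\pi_\Omega),\qquad k(t)=\log|\Omega|-\mathsf S(Z_t),\qquad \mathcal V(t)=\mathbb E\,\mathrm{KL}(\mathrm{law}(V_t\mid X_t)\,\|\,\gamma).$$
Relative entropy with respect to $f_*$ does not increase. Since $W\ge0$ and $\mathsf S(Z_t)\ge\mathsf S(X_t)$, this gives
$$\mathcal V(t)\le k_0-k(t).\tag{6}$$

Let $\nabla\phi_t$ be the Brenier map from the law of $Z_t$ to $\pi_\Omega$, with $\phi_t(0)=0$. Put
$$\psi(t)=\max_{Y\sim\pi_\Omega}\mathbb E[Z_t\cdot Y]=\mathbb E\phi_t(Z_t)+\int\phi_t^*\,d\pi_\Omega ,$$
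where the maximum is over couplings. With $H(e)=\max_{y\in\Omega}y\cdot e$, define
$$\Psi(t)=\psi(t)+\mathbb E\sum_{s\le t}(t-s)H(-\Delta V_s),$$
where the sum runs over jumps.

*Step 1: a second difference.* Fix $t>0$ and write $Z=Z_t$, $V=V_t$. Let $r>0$ be the density of $Z$. Let $\bar v(z)$ and $\Theta(z)$ be the mean and covariance of $V$ given $Z=z$. All three are smooth.

With $Y=\nabla\phi_t(Z)$, Young's inequality gives
$$\phi_{t\pm\delta}^*(Y)\ge Y\cdot(Z\pm\delta\bar v(Z))-\phi_{t\pm\delta}(Z\pm\delta\bar v(Z)).$$
We also have $Z_{t\pm\delta}=Z\pm\delta V+\sum(\delta-|s-t|)\Delta V_s$, summed over the jumps between $t$ and $t\pm\delta$. Every subgradient of $\phi_{t\pm\delta}$ lies in $\Omega$, so $\phi_{t\pm\delta}(z+e)\ge\phi_{t\pm\delta}(z)-H(-e)$. Combining these facts,
$$\Psi(t+\delta)+\Psi(t-\delta)-2\Psi(t)\ge\sum_\pm\mathbb E\big[\phi_{t\pm\delta}(Z\pm\delta V)-\phi_{t\pm\delta}(Z\pm\delta\bar v(Z))\big].\tag{7}$$

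*Step 2: the limit $\delta\to0$.* By Jensen's inequality, each bracket in (7) has nonnegative conditional mean given $Z$. We may therefore insert a cutoff $\chi\in C_c^\infty$ with $0\le\chi\le1$. For $R$-Lipschitz $\phi$ with $\phi(0)=0$, consider
$$I_\phi(\delta)=\mathbb E\big[\chi(Z)\big(\phi(Z+\delta V)-\phi(Z+\delta\bar v(Z))\big)\big].$$

In the first term, condition on $(X_t,V)$ and integrate in the variable $z+\delta V$. In the second, integrate in the variable $z+\delta\bar v(z)$. All dependence on $\delta$ now lies in smooth, compactly supported factors. Since $V$ has all moments, $I_\phi'''$ is bounded near zero, uniformly in $\phi$. Differentiating at zero for smooth $\phi$, and then approximating, gives
$$I_\phi(\delta)=\frac{\delta^2}2\int\phi\sum_{i,j}\partial_i\partial_j(\chi r\Theta_{ij})+O(|\delta|^3)$$
uniformly in $\phi$.

As $\delta\to0$, we have $\phi_{t\pm\delta}\to\phi_t$ locally uniformly. The distributional Hessian of $\phi_t$ dominates its almost-everywhere Hessian $\nabla^2\phi_t$. Letting $\chi\uparrow1$, we get
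$$\liminf_{\delta\to0}\frac{\Psi(t+\delta)+\Psi(t-\delta)-2\Psi(t)}{\delta^2}\ge\mathbb E\operatorname{tr}(\nabla^2\phi_t\,\Theta)\ge d+\mathbb E\log\det\nabla^2\phi_t+\mathbb E\log\det\Theta .$$

The Monge–Ampère equation $\det\nabla^2\phi_t=r|\Omega|$ gives $\mathbb E\log\det\nabla^2\phi_t=k(t)$. Convexity of KL and the maximum-entropy property of Gaussians give
$$2\mathcal V(t)\ge2\,\mathbb E\,\mathrm{KL}(\mathrm{law}(V\mid Z)\|\gamma)\ge\mathbb E|V|^2-d-\mathbb E\log\det\Theta .$$
By (6), the lower limit is therefore at least
$$c(t):=\mathbb E|V_t|^2+3k(t)-2k_0.$$

*Step 3: integration.* Both $\Psi$ and $c$ are continuous; for $k$ this uses $\eta>0$. By Schwarz's criterion for symmetric second derivatives, $\Psi(t)-\int_0^t(t-s)c(s)\,ds$ is convex.

Testing $\psi(t)$ with $Y=\nabla\phi_0(Z_0)$, which is independent of $V_0$, shows that $\Psi(t)\ge\Psi(0)$. So this convex function has nonnegative initial slope. Hence
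$$\Psi(T)\ge\Psi(0)+\int_0^T(T-t)c(t)\,dt .$$
On the other hand,
$$\tfrac12\mathbb E|Z_T|^2-\tfrac12\mathbb E|Z_0|^2=\int_0^T(T-t)\mathbb E|V_t|^2dt+\mathbb E\sum_{s\le T}(T-s)X_s\cdot\Delta V_s .$$
Now $\frac12W_2^2(Z_t,\pi_\Omega)=\frac12\mathbb E|Z_t|^2-\psi(t)+\text{const}$, and this is nonnegative at $t=T$. Subtracting the two displays gives
$$0\le\tfrac12W_2^2(Z_0,\pi_\Omega)+\int_0^T(T-t)(2k_0-3k(t))\,dt+\mathbb E\sum_{s\le T}(T-s)\max_{y\in\Omega}(X_s-y)\cdot\Delta V_s .\tag{8}$$

*Step 4: the boundary term.* The normal part of $\Delta V_s$ is a negative multiple of $u$. By (2), it contributes nonpositively to the last term of (8). This is the analogue of the signed boundary term in [DFZ26].

The tangential part has norm at most $\theta(|V_{s-}|+|G|)$. Its contribution is at most $T\theta\,\mathbb E\int_0^T\lambda Q\,dt$, where $Q=(|X_t|+R)(|V_t|+\sqrt d)$. By Cauchy–Schwarz, Lemma 6 and $\lambda\le\Lambda|V_t|$, this is at most $\mathrm{poly}\cdot\theta\sqrt\Lambda$, which is negligible.

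Use concavity of entropy in (8) and let $\eta\to0$. Then $\mathsf S(\bar X+\eta G)\to\mathsf S(\bar X)$. Since $\frac12W_2^2(\rho,\pi_\Omega)\le\tau^2k_0$ and $T=4\tau$, we obtain
$$\log|\Omega|-\mathsf S(\bar X)\le\tfrac{17}{24}k_0+\text{negligible}.$$

Finally, let $p_0=\mathbb P(\bar X\notin\Omega)$. Conditioned on being outside $\Omega$, the entropy of $\bar X$ is at most $\frac d2\log(\mathrm{poly}/p_0)$, by its second moment. Also $|\log|\Omega||$ and $k_0$ are poly. Split $\mathsf S(\bar X)$ according to whether $\bar X\in\Omega$. This shows that conditioning adds at most $\mathrm{poly}\cdot\sqrt{p_0}$ to the last bound, which is negligible by Lemma 6. ∎

### 2.4 Simulation from an oracle

**Lemma 8.** Consider a flight from a point $x$ with $|x|\le\Lambda^2$, whose velocity $v$ has a density satisfying (4). On the event $|v|\le\Lambda$, its duration (truncated at $T$) and the next velocity can be sampled with TV error at most $\Lambda^{-3}$ on average over $v$. This takes $O(\log^3\Lambda)$ separation queries or $O(d\log^3\Lambda)$ membership queries.

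*Proof.* The accuracies $\omega,\eta,\zeta$ below are inverse powers of $\Lambda$, with $\zeta$ chosen last. Bisection evaluates $g$ to any such accuracy with $O(\log\Lambda)$ queries.

*Duration.* Put $w(s)=W(x+sv)$. The duration has density $(w')_+e^{-\Gamma}$, where $\Gamma(s)=w(s)-\min_{[0,s]}w$. Both factors are monotone, so this density has total variation $O(\Lambda^2)$ as a function. Averaging it over grid cells of length $\omega$ changes it by $O(\Lambda^2\omega)$ in $L^1$. It therefore suffices to find the correct cell and output a uniform point in it.

Draw a standard exponential variable $E$ and solve $\Gamma(s)=E$ by binary search on the grid. Ternary search on the convex function $w$ evaluates $\Gamma$ within $\zeta$ using $O(\log^2\Lambda)$ queries. All comparisons are correct unless $E$ is within $\zeta$ of a grid value of $\Gamma$. That event has probability $O(\zeta T/\omega)$.

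*Normal.* At the jump location $z$, put
$$D(z)=\eta^{-1}\sum_{i=1}^d\big[g(z+\eta e_i)+g(z-\eta e_i)-2g(z)\big].$$
Each coordinate of $p(z)$ lies between the corresponding backward and forward difference quotients. So $d+1$ approximate values of $g$ determine $p(z)$ within $D(z)+2d\zeta/\eta$.

With a separation oracle, instead find $\hat g\in[g(z)-\zeta,g(z))$ and query $z/\hat g\notin\Omega$. Scale the returned normal $\hat p$ so that $\hat p\cdot z=\hat g$. Then
$$g(y)\ge\hat p\cdot y\ge g(z)+\hat p\cdot(y-z)-\zeta\qquad\text{for all }y.$$
Taking $y=z\pm\eta e_i$ gives the same error bound.

To bound $D$, move one difference from $g$ onto the density of $x+sv$. For each fixed $s$, this gives
$$\mathbb E_vD(x+sv)\le d\min(2,\eta\|\nabla q\|_1/s).$$
On $|v|\le\Lambda$, the joint density of velocity and duration is at most $\Lambda^2q(v)$. So the mean of $D(z)$ over the relevant event is at most $\Lambda^{C}\sqrt\eta$.

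*New velocity.* For $|v|\le\Lambda$, the law (3) is $\Lambda^C$-Lipschitz in $u$ in TV. Indeed, a small change of $u$ slightly rotates and translates its density $q'$, and $\int(1+|v'|)|\nabla q'|\le\Lambda^C$. Since $|p|\ge1/R$, suitable choices of $\omega,\eta,\zeta$ finish the proof. ∎

*Proof of Proposition 4.* Start uniformly in $B$, so that the initial relative entropy is at most $d\log R$. Run $O(\log(2dR/\varepsilon))$ rounds, aborting if a round ends outside $\Omega$.

Condition on no abort so far. By Lemmas 5 and 6, each round multiplies the supremum of the density by at most one plus a negligible quantity. So the assumption $\rho\le2/|B|$ persists. Lemma 7 and Pinsker's inequality then give TV error at most $\varepsilon/2$.

Also abort if the speed or the total number of flights exceeds $\Lambda$. This has negligible probability, since $\mathbb EN$ and $\mathbb E\sup_t|V_t|^2\le d+(d+2)\mathbb EN$ are poly. By Lemma 8, the simulation can be coupled to agree with the exact process except with probability $\Lambda^{-2}$. Disagreement adds at most one flight in expectation. Lemma 6 now gives the query bound. ∎

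## 3. Proof of Theorem 1

Put $M=\lceil C(n\log(2nh)+|y|^2/h+\log(1/\varepsilon))\rceil$ and $\ell=\sqrt{hM}$.

### Restricted Gaussians

First let the target be $N(y,hI)$ restricted to a closed convex set $K\supset B$. The Gaussian mass of $K$ is at least $e^{-|y|^2/2h}(Cnh)^{-n/2}$. The mass outside $y+\ell B$ is at most $2^{n/2}e^{-M/4}$. So further restriction to $y+\ell B$ changes the target by at most $\varepsilon/2$. Call the restricted measure $\nu$.

The function $r(x)=\ell e^{-|x-y|^2/2\ell^2}$ is concave and 1-Lipschitz on $y+\ell B$. Hence
$$\Omega=\{(x,z)\in\mathbb R^{n+M}:\ x\in K,\ |x-y|\le\ell,\ |z|\le r(x)\}$$
is convex, and $B\subset\Omega\subset3\ell B$. A query to $\Omega$ costs one query to $K$. Since $r^M\propto e^{-|x-y|^2/2h}$, the $x$-marginal of $\pi_\Omega$ is $\nu$.

The uniform measure on $\ell B\subset\mathbb R^M$ is a projection of the sphere of radius $\ell$ in $\mathbb R^{M+2}$. By (F1), both it and $\nu$ satisfy $T_2(h)$. The 2-Lipschitz map $(x,w)\mapsto(x,r(x)w/\ell)$ sends their product to $\pi_\Omega$. Proposition 4 therefore applies with $\tau=2\sqrt h$, and gives the claimed bounds.

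### General potentials

We use the exponential lifting of Kook and Vempala. Normalize $U(0)=0$, so that $U\ge-10n$ everywhere and $U\le10n$ on $B$. Put $\lambda=\sqrt{M/h}$. The target is the $x$-marginal of the density proportional to
$$e^{-\lambda s-|x-y|^2/2h}\,\mathbf 1\{U(x)\le\lambda s\}.$$

By (F4), $\mathbb E|x-y|^2=O(hM)$ and $|\mathbb Es|=O(\ell)$. By (F1), $\operatorname{Var}(|x-y|^2/2h)=O(M)$. The variance bound in (F4) then gives $\operatorname{Var}s=O(h)$.

Let $t=s+N(0,h)$. Given $t$, the pair $(x,s)$ is a restricted Gaussian centered at $(y,t-\lambda h)$. Its constraint set contains the unit ball around $(0,10n/\lambda+1)$. So for $|t|=\tilde O(\ell)$, the previous case samples this conditional law within the claimed budget.

It remains to sample $t$. Write its density as $e^{-\varphi}$. Then $0\le\varphi''\le1/h$ and $h\varphi'(t)=t-\mathbb E[s\mid t]$. Since $\operatorname{Var}t\asymp h$, the peak density is of order $h^{-1/2}$, and a mode $t_*$ satisfies $|t_*|=O(\ell)$.

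Fix a small constant $c_0$. By (F1), logarithmically many conditional samples estimate $\varphi'(t)$ within $c_0/(4\sqrt h)$ with high probability. So $O(\log M)$ bisection steps find a point $t_0$ with $|\varphi'(t_0)|\le c_0/\sqrt h$.

Between $t_*$ and $t_0$, the density is at least $ch^{-1/2}e^{-c_0|t-t_*|/\sqrt h}$. Its integral is at most one, which forces $|t_0-t_*|=O(\sqrt h)$. Hence the uniform density on $[t_0,t_0+\sqrt h]$ is at most $Ce^{-\varphi}$.

From this start, run the Gibbs chain $t\to(x,s)\to t$. It is the proximal sampler for the one-dimensional law of $s$, whose Poincaré constant is $O(h)$. It therefore contracts $\chi^2$-divergence by a constant factor per step [CCSW22], and $O(\log(1/\varepsilon))$ steps suffice. The iterates keep density at most $Ce^{-\varphi}$, so $|t|=\tilde O(\ell)$ with high probability; abort otherwise. ∎

## 4. Proof of Theorem 2

Choose a small $\alpha>0$, specified below, and put $h=\kappa/\alpha$. Rescale space by $h^{-1/2}$, so that $\mathbb E_\pi XX^\top\preceq\alpha I$.

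Let $\pi_y\propto e^{-|x-y|^2/2}\pi$, with mean $a(y)$ and covariance $A(y)$. Let $\mu=\pi*\gamma=e^{-F}$. Then
$$\nabla F(y)=y-a(y),\qquad\nabla^2F=I-A,\qquad0\preceq A\preceq I.$$

The proximal sampler $P$ moves from $y$ to $x+G$, where $x\sim\pi_y$. It preserves $\mu$. Given a sample $y$ from $\mu$, one more draw from $\pi_y$ gives a sample from $\pi$. We show that polylogarithmically many steps of $P$ suffice.

### 4.1 Preliminary estimates

**Lemma 9.** If $\alpha\le c/\log^2n$, then $\mu(\|A\|>1/4)\le8e^{-c/\alpha}$.

*Proof.* Let $X\sim\pi$ have covariance $\Sigma$. Using independent Gaussians, put
$$X'=X+N(0,\alpha I-\Sigma),\quad Y'=X'+N(0,(1-\alpha)I),\quad Y=Y'+N(0,\Sigma).$$
Then $Y\sim\mu$, and $X'$ has covariance $\alpha I$.

Let $e^{-F'}$ be the density of $Y'$. We always have $0\preceq\nabla^2F'\preceq2I$. By (F2), $\nabla^2F'(Y')\succeq(1-3\alpha)I$ outside an event $\mathcal E$ of probability at most $e^{-c/\alpha}$. Moreover,
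$$\nabla^2F(Y)=\mathbb E[\nabla^2F'(Y')\mid Y]-\operatorname{Cov}(\nabla F'(Y')\mid Y).$$
Given $Y$, the law of $Y'$ is $1/\alpha$-strongly log-concave. So the last term is at most $4\alpha I$. Thus $\|A(Y)\|\le7\alpha+\mathbb P(\mathcal E\mid Y)$, and Markov's inequality finishes the proof. ∎

**Gradient bound.** We have $\nabla Pf(y)=\operatorname{Cov}_{\pi_y}(x,(f*\gamma)(x))$. Cauchy–Schwarz and (F1) give
$$|\nabla Pf|\le\|f\|_\infty,\qquad|\nabla Pf|^2\le\|A\|\,P|\nabla f|^2 .$$
Fix an integer $k$. Let $b(y)$ be the probability that the chain from $y$ visits $\{\|A\|>1/4\}$ at one of the times $0,\dots,k-1$. Iterating, and using Lemma 9,
$$|\nabla P^kf|^2\le(4^{1-k}+b)\|f\|_\infty^2,\qquad\int b\,d\mu\le8ke^{-c/\alpha}.\tag{9}$$

**Concentration.** The operator $P$ does not increase Lipschitz constants. By (F1), $\log Pe^f\le Pf+\|f\|_{\rm Lip}^2$. Hence
$$\log P^je^f\le P^jf+j\|f\|_{\rm Lip}^2.\tag{10}$$

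**Coupling.** Given states $z,y$, put $w=z-y$ and $D(z,y)=w\cdot(\nabla F(z)-\nabla F(y))\ge0$. Applying $T_2(1)$ in both directions gives
$$W_2^2(\pi_z,\pi_y)\le\mathrm{KL}(\pi_z\|\pi_y)+\mathrm{KL}(\pi_y\|\pi_z)=w\cdot(a(z)-a(y))=|w|^2-D.\tag{11}$$
Couple $\pi_z$ and $\pi_y$ optimally, and add the same Gaussian to both. The new difference $w^+$ has mean $a(z)-a(y)$. Therefore
$$\mathbb E|w^+|^2\le|w|^2-D,\qquad\mathbb E|w^+-w|^2\le D.\tag{12}$$

### 4.2 The symmetric case

By (12), if the coupling contracts slowly, the difference vector barely moves. Meanwhile the stationary chain forgets its past, so it becomes independent of that vector. Lemma 11 shows that such independence forces contraction.

Let $\delta=(\varepsilon/n)^{C_1}$. Take $k=\lceil C_2\log(n/\delta)\rceil$ and $\alpha^{-1}=C_2\log^2(n/\delta)$, with $C_1,C_2$ large. In particular, $\mu(\|A\|>1/4)\le\delta$.

**Lemma 10.** $\int\mathrm{TV}(P^k(y,\cdot),\mu)\,\mu(dy)\le\delta$.

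*Proof.* Let $p_k(y,z)$ be the transition density. By (9) and duality,
$$\int|\nabla_yp_k(y,z)|\,dz\le n(4^{1-k}+b(y))^{1/2}.$$
Apply the $L^1$ inequality in (F3) to $y\mapsto p_k(y,z)$ under $\mu$, and integrate over $z$. The result is at most $Cn^{3/2}(4^{1-k}+8ke^{-c/\alpha})^{1/2}\le\delta$. ∎

Define
$$\beta(y,w)=F(y+w)-F(y)-\nabla F(y)\cdot w.$$
This function is convex in $w$. It satisfies $0\le\beta\le|w|^2/2$ and $\beta(y,w)\le D(y+w,y)$.

**Lemma 11.** Let $w$ be independent of $Y\sim\mu$. Suppose $\mathbb Ee^{\theta\cdot w}\le3e^{\sigma^2|\theta|^2/2}$ for all $\theta\in\mathbb R^n$, where $\sigma\ge1$. Then
$$\mathbb E\beta(Y,w)\ge\frac{\mathbb E|w|^2}{240\sigma}-n\sigma\delta .$$

*Proof.* For a unit vector $e$ and a symmetric matrix $Q$, (F1) gives
$$\langle Q,\partial_eA(y)\rangle=\operatorname{Cov}_{\pi_y}\big((x-a)^\top Q(x-a),\,e\cdot x\big)\le2\|Q\|_F .$$
So $A$ is 2-Lipschitz in Frobenius norm.

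Fix $0\le s\le s_0:=1/(40\sigma)$ and put $Z=Y+sw$. Let $\Pi(Z)$ project onto the eigenspaces of $A(Z)$ with eigenvalue above $1/2$, and let $r(Z)$ be its rank. When $\|A(Y)\|\le1/4$, we have
$$r(Z)/16\le\|A(Z)-A(Y)\|_F^2\le4s^2|w|^2.$$
Hence $\mathbb Er(Z)\le64s^2\mathbb E|w|^2+n\delta$.

For a fixed projection $\Pi$ of rank $r\ge1$,
$$\mathbb Ee^{|\Pi w|^2/4\sigma^2}=\mathbb Ee^{\Pi G\cdot w/(\sqrt2\sigma)}\le3\cdot2^{r/2}\le e^{2r}.$$
The bound $e^{2r}$ also holds for $r=0$.

Since $\mu$ is a Gaussian convolution, the mutual information satisfies $I(w;Z)\le s^2\mathbb E|w|^2/2$. Apply the Donsker–Varadhan inequality to the joint law of $(w,Z)$ and the product of its marginals. It gives
$$\mathbb E|\Pi(Z)w|^2\le4\sigma^2\big(2\,\mathbb Er(Z)+I(w;Z)\big)\le514\sigma^2s^2\,\mathbb E|w|^2+8n\sigma^2\delta .$$
Since $514\sigma^2s^2\le1/3$, it follows that
$$\mathbb E\,w^\top(I-A(Z))w\ge\tfrac12\mathbb E\big(|w|^2-|\Pi(Z)w|^2\big)\ge\tfrac13\mathbb E|w|^2-4n\sigma^2\delta .$$
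Now use $\beta(Y,w)=\int_0^1(1-s)\,w^\top(I-A(Y+sw))w\,ds$. The integrand is nonnegative, so we may keep only the range $s\le s_0$. ∎

**Convergence from the origin.** Let $\nu_j=P^j(0,\cdot)$ and $\Delta_j=W_2^2(\nu_j,\mu)$. By symmetry, each $\nu_j$ has mean zero. Set $J=C_3(k+1)k^5$, with $C_3$ a large integer, and $\sigma^2=2J$.

Fix $j\le J$. Couple $Z_0\sim\nu_j$ and $Y_0\sim\mu$ optimally, and evolve them by the coupling above. Put $w_i=Z_i-Y_i$ and $\mathcal D=\sum_{i=0}^k\mathbb ED(Z_i,Y_i)$. By (12),
$$\mathcal D\le\Delta_j-\Delta_{j+k+1},\qquad\mathbb E|w_k-w_0|^2\le k\mathcal D .$$
Convexity of $\beta$ gives
$$\mathbb E\beta(Y_k,w_0/2)\le\tfrac12\mathbb E\beta(Y_k,w_k)+\tfrac14\mathbb E|w_0-w_k|^2\le k\mathcal D .$$

By (10) and log-concavity of $\mu$, we have $\mathbb E|w_0|^4\le Cn^2\sigma^4$. By Lemma 10, $Y_k$ can be coupled to equal some $Y\sim\mu$ independent of $(Z_0,Y_0)$, except with probability $\delta$. Therefore
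$$\mathbb E\beta(Y,w_0/2)\le k\mathcal D+Cn\sigma^2\sqrt\delta.\tag{13}$$

To apply Lemma 11, we discard a small event. By Lemma 10, some $\nu_*=P^k(y_*,\cdot)$ is within $\delta$ of $\mu$ in TV. Define
$$\mathcal G=\{y:\mu(y)\le2\min(\nu_*(y),\nu_*(-y))\}.$$
Since $\mu$ is symmetric, $\mu(\mathcal G^c)\le4\delta$. By (10),
$$\mathbb E[e^{\theta\cdot Y_0}\mathbf 1_{\mathcal G}(Y_0)]\le2\min_\pm\int e^{\pm\theta\cdot y}d\nu_*\le2e^{k|\theta|^2},\qquad\mathbb Ee^{\theta\cdot Z_0}\le e^{j|\theta|^2}.$$
By Cauchy–Schwarz, the law of $w_0/2$ conditioned on $Y_0\in\mathcal G$ satisfies the hypothesis of Lemma 11. Consequently,
$$\mathbb E\beta(Y,w_0/2)\ge\frac{\Delta_j}{960\sigma}-Cn\sigma^2\sqrt\delta .$$

Together with (13), this yields
$$\Delta_{j+k+1}\le\Big(1-\frac1{960k\sigma}\Big)\Delta_j+Cn\sigma^2\sqrt\delta .$$
There are $C_3k^5$ blocks, while $k\sigma\le2\sqrt{C_3}\,k^4$ and $\Delta_0\le2n$. Hence
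$$\Delta_J\le2ne^{-k}+CnJ^2\sqrt\delta\le\varepsilon^2/4.$$
By (11) and joint convexity of KL, the final draw from $\pi_y$ with $y\sim\nu_J$ has relative entropy at most $\Delta_J$ with respect to $\pi$. Its TV error is at most $\varepsilon/2$.

### 4.3 The general case

Take $k=\lceil C\log(n/\varepsilon)\rceil$ and $\alpha^{-1}=C'n^{1/3}\log^2(n/\varepsilon)$, with $C'$ large. Start the chain from $\gamma$. Let $X\sim\pi$. We will interpolate between $\gamma$ and $\mu$ through the laws of $sX+G$, and show that $b$ has small mean along the whole path.

We may assume $b$ is not almost everywhere zero. Let $\Phi$ be the standard normal distribution function, and put
$$u(y)=\Phi^{-1}\big(\mathbb E\,b(y+G/\sqrt2)\big).$$
Since $0\le b\le1$, the Neyman–Pearson lemma for Gaussian shifts shows that $u$ is $\sqrt2$-Lipschitz. With $Y_s=sX+G/\sqrt2$, we have
$$\mathbb E\,b(sX+G)=\mathbb E\,\Phi(u(Y_s)).$$

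By (F3), each $Y_s$ with $s\in[0,1]$ has Poincaré constant at most one. So $u(Y_s)$ has variance at most two and exponential tails about its mean. At $s=1$, (9) and Chebyshev's inequality give $\Phi(\mathbb Eu(Y_1)-2)\le16ke^{-c/\alpha}$. Hence
$$\mathbb Eu(Y_1)\le-c_1\alpha^{-1/2}$$
for an absolute constant $c_1>0$.

Put $\bar u(x)=\mathbb Eu(x+G/\sqrt2)$. Then $\nabla^2\bar u(x)=\sqrt2\,\mathbb E[\nabla u(x+G/\sqrt2)\otimes G]$, which has Frobenius norm at most two by Bessel's inequality. Apply (F3) to each coordinate of $\nabla\bar u(sX)$. This gives
$$\Big|\frac d{ds}\mathbb Eu(Y_s)\Big|=|\mathbb E\,X\cdot\nabla\bar u(sX)|\le\sqrt{2\alpha}+C\sqrt{n\alpha}\,\sqrt{\alpha\log n}\le\tfrac12c_1\alpha^{-1/2}.$$
The last inequality is where the factor $n^{1/3}$ is needed.

Thus $\mathbb Eu(Y_s)\le-\frac12c_1\alpha^{-1/2}$ for all $s\in[0,1]$. Exponential concentration now gives $\mathbb E\,b(sX+G)\le Ce^{-c/\sqrt\alpha}$. For $|f|\le1$, (9) yields
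$$\Big|\int f\,d\mu-\int P^kf\,d\gamma\Big|\le\int_0^1\mathbb E\,|X|\,|\nabla P^kf(sX+G)|\,ds\le\sqrt n\,\big(4^{1-k}+Ce^{-c/\sqrt\alpha}\big)^{1/2}\le\varepsilon/2 .$$

### 4.4 Query count

In both cases the chain takes polylogarithmically many steps. By (12), its $W_2$ distance to $\mu$ never increases. So every iterate has second moment $O(n)$.

By (10), together with Gaussian concentration for the start in case (b), all iterates satisfy $|y|^2=\tilde O(n)$ except with probability $\varepsilon/4$. Abort otherwise. In the original coordinates, this condition is $|y|^2/h=\tilde O(n)$.

Implement each draw from $\pi_y$ by Theorem 1, with total error $\varepsilon/4$. Each costs $\tilde O(n^2\sqrt h)$ membership queries or $\tilde O(n\sqrt h)$ separation queries. Finally, $h=\tilde O(\kappa)$ in case (a), and $h=\tilde O(\kappa n^{1/3})$ in case (b). ∎

## 5. Proof of Theorem 3

Let $o_1,\dots,o_n$ be a uniformly random orthonormal basis, and put
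$$K=\{x:|o_i\cdot x|\le\sqrt3\text{ for all }i\}.$$
This body is symmetric and isotropic. The oracle returns the first violated constraint.

Under either target, $|x|^2\ge n/4$ with probability $1-o(1)$. Stop the sampler after $q$ queries, where $q$ is ten times its expected query bound. For large $n$, it still finds a point $x\in K$ with $|x|^2\ge n/4$ with probability at least $1/2$. We may assume $q\le n/24$.

Fix the algorithm's randomness. Fix also one of the $(2n+1)^q$ answer patterns, in which each answer is "inside" or a signed index. Let $I$ be the set of indices in the pattern. The output $x$ under this pattern is a function of $(o_i)_{i\in I}$ alone.

Success requires the component $x'$ of $x$ orthogonal to those vectors to satisfy $|x'|^2\ge n/4-3q\ge n/8$. Given $(o_i)_{i\in I}$, the vector $(o_i\cdot x)_{i\notin I}$ has the law of $|x'|G/|G|$ in dimension $n-|I|$. So success also requires either $|G|^2>2n$ or $\max_i|G_i|\le7$. This has probability at most $2e^{-cn}$.

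A union bound over patterns gives $1/2\le2(2n+1)^qe^{-cn}$. Therefore $q=\Omega(n/\log n)$. ∎

## References

- [BGL14] D. Bakry, I. Gentil, M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators.* Springer, 2014.
- [CCSW22] Y. Chen, S. Chewi, A. Salim, A. Wibisono. Improved analysis for a proximal algorithm for sampling. COLT 2022.
- [CL71] C. Cercignani, M. Lampis. Kinetic models for gas-surface interactions. *Transport Theory Statist. Phys.*, 1971.
- [CV18] B. Cousins, S. Vempala. Gaussian cooling and $O^*(n^3)$ algorithms for volume and Gaussian volume. *SIAM J. Comput.*, 2018.
- [DFZ26] H. Du, Q. Feng, L. Zhu. Sharp hypocoercive convergence estimates for underdamped Langevin dynamics with specular reflection. arXiv, August 2026.
- [EL26] A. Eberle, F. Lörler. Space-time divergence lemmas and optimal non-reversible lifts of diffusions on Riemannian manifolds with boundary. arXiv:2412.16710.
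- [FMW16] M. Fradelizi, M. Madiman, L. Wang. Optimal concentration of information content for log-concave densities. *High Dimensional Probability VII*, 2016.
- [K23] B. Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. *Ars Inveniendi Analytica*, 2023.
- [KL24] B. Klartag, J. Lehec. Isoperimetric inequalities in high-dimensional convex sets. arXiv:2406.01324.
- [KLS95] R. Kannan, L. Lovász, M. Simonovits. Isoperimetric problems for convex bodies and a localization lemma. *Discrete Comput. Geom.*, 1995.
- [KLS97] R. Kannan, L. Lovász, M. Simonovits. Random walks and an $O^*(n^5)$ volume algorithm for convex bodies. *Random Structures Algorithms*, 1997.
- [KV25] Y. Kook, S. Vempala. Faster logconcave sampling from a cold start in high dimension. arXiv:2505.01937.
- [KV26] Y. Kook, S. Vempala. Thin-shell stability of Gaussian cooling: logconcave sampling with sesteric complexity from a cold start. arXiv:2609.15884.
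- [L26] J. Lu. A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics. arXiv:2605.01933.
- [LPST26] Y. P. Liu, R. Peng, A. Stepin, C. Tang. Near-optimal oracle bounds for isotropic rounding. arXiv:2610.06706.
- [LST21] Y. T. Lee, R. Shen, K. Tian. Structured logconcave sampling with a restricted Gaussian oracle. COLT 2021.
- [LSV18] Y. T. Lee, A. Sidford, S. Vempala. Efficient convex optimization with membership oracles. COLT 2018.
- [MDS20] M. Michel, A. Durmus, S. Sénécal. Forward event-chain Monte Carlo. *J. Comput. Graph. Statist.*, 2020.
- [MSWW26] S. Mitra, V. Srinivasan, X. Wang, A. Wibisono. Accelerated mixing time of randomized Hamiltonian Monte Carlo. arXiv:2607.12902.
- [MW26] P. Monmarché, L. Wang. On the entropic convergence for piecewise deterministic samplers: speedup and obstruction. arXiv:2606.26086.
- [V26] S. Vempala. A nearly quadratic lower bound for linear optimization over convex bodies in the membership oracle model. arXiv:2609.30215.
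- [Vi03] C. Villani. *Topics in Optimal Transportation.* AMS, 2003.
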